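\documentclass[12pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\BC{\mathbb C}
\def\BZ{\mathbb Z}
\def\BR{\mathbb R}
\def\BK{\mathbb K}
\def\BH{\mathbb H}
\def\CA{\mathcal A}
\def\CE{\mathcal E}
\def\CF{\mathcal F}
\def\CK{\mathcal K}
\def\CM{\mathcal M}
\def\CO{\mathcal O}
\def\CQ{\mathcal Q}
\def\CR{\mathcal R}
\def\CS{\mathcal S}
\def\CV{\mathcal V}
\def\CZ{\mathcal Z}
\def\fS{\mathfrak S}
\def\la{\langle}
\def\ra{\rangle}
\def\ve{\varepsilon}
\def\st{\mathrm{st}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Log}{Log}
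\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title[Langlands duality for the KBSM]{Langlands duality for the Kauffman bracket skein module of closed 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\em Mathematics Classification:} Primary 57K31. Secondary 57K16.}

\begin{abstract}
We prove the Langlands duality conjecture of Ben-Zvi, Gunningham, Jordan and Safronov for the pair $(SL_2,PGL_2)$. For every closed oriented $3$-manifold, the generic Kauffman bracket skein module and the generic $PGL_2$ skein module have the same dimension. We also prove the refined form of the duality, which exchanges the homological grading with the twisting.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

Przytycki \cite{Pr} and Turaev \cite{Tu} attached to every oriented $3$-manifold its Kauffman bracket skein module (KBSM). This module deforms the ring of $SL_2$-characters of the fundamental group \cite{Bu,PS}. It has been determined for some families of manifolds, such as the exteriors of two-bridge knots and links \cite{Le06,LT}. There is a similar module for every reductive group $G$, and for a closed manifold and a generic parameter it is finite-dimensional \cite{GJS}.

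These spaces are expected to consist of states of the gauge theory of Kapustin and Witten \cite{KW}, in which $S$-duality exchanges $G$ with its Langlands dual. This led Ben-Zvi, Gunningham, Jordan and Safronov to conjecture that Langlands dual groups have generic skein modules of the same dimension, for every closed oriented $3$-manifold \cite{Jo}. The conjecture has been checked on special families, notably products of a surface with a circle, by computing the two sides separately; see \cite{Jo} and \cite{GM,DW,GJV}. To our knowledge it has remained open even for the KBSM, where the dual group is $PGL_2$. Here we prove this case for all closed oriented $3$-manifolds.

\subsection{Skein modules}

Throughout, $M$ is a closed connected oriented $3$-manifold and $\BK=\BC(t)$. The KBSM $\CS(M)$ is the $\BK$-vector space spanned by isotopy classes of framed links in $M$, subject to the Kauffman relations
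$$L_+=tL_0+t^{-1}L_\infty,\qquad L\sqcup\bigcirc=-(t^2+t^{-2})L.$$
Here $L_0$ and $L_\infty$ are the two smoothings of a crossing of $L_+$.

This is the skein module of the Temperley--Lieb category, whose simple objects $V_0,V_1,\dots$ are the irreducible representations of quantum $SL_2$. The objects $V_{2n}$ are the irreducible representations of quantum $PGL_2$. Accordingly, $\CS_{PGL_2}(M)$ is spanned by ribbon graphs in $M$ whose edges carry even numbers of strands and whose vertices carry Temperley--Lieb diagrams, modulo the linear relations among such graphs that hold in a ball.

Let $\beta\subset M$ be an unframed link. The {\em twisted skein module} $\CS(M,\beta)$ is spanned by framed links in $M\setminus\beta$, modulo the Kauffman relations and the rule that pushing a strand through $\beta$ changes the sign. It is graded by the class of a link in $H_1(M;\BZ/2)$. If $\beta+\beta'=\partial C$ modulo $2$, then $L\mapsto(-1)^{L\cdot C}L$ identifies $\CS(M,\beta)$ with $\CS(M,\beta')$. For $a,b\in H_1(M;\BZ/2)$ we therefore write $\CS_a^b(M)$ for the part of degree $a$ of $\CS(M,\beta)$, where $[\beta]=b$.

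\subsection{Main Results}

\begin{thm}\label{duality}
For every closed oriented $3$-manifold $M$,
$$\dim_\BK\CS(M)=\dim_\BK\CS_{PGL_2}(M).$$
\end{thm}

We have $\CS(M)=\bigoplus_a\CS_a^0(M)$ and $\CS_{PGL_2}(M)\cong\bigoplus_b\CS_0^b(M)$, see Lemma \ref{pgl}. Classically, the summands with $b\ne0$ describe the $PGL_2(\BC)$-representations that do not lift to $SL_2(\BC)$. The refined conjecture of \cite{Jo} says that duality exchanges the two indices. We prove that there is in fact a symmetry of order six.

The function $\kappa\mapsto\la\kappa^3,[M]\ra$ on $H^1(M;\BZ/2)$ is linear, since $\kappa^2\kappa'+\kappa\kappa'^2=Sq^1(\kappa\kappa')=0$. Let $w\in H_1(M;\BZ/2)$ be the class with $\la\kappa,w\ra=\la\kappa^3,[M]\ra$. Equivalently, $S\cdot w\equiv\chi(S)\pmod 2$ for every closed embedded surface $S\subset M$.

\begin{thm}\label{triality}
Let $a,b,c\in H_1(M;\BZ/2)$ satisfy $a+b+c=w$. Then $\dim\CS_a^b(M)$ is unchanged by every permutation of $a,b,c$. In particular, $\dim\CS_a^b(M)=\dim\CS_b^a(M)$ for all $a,b$.
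\end{thm}

\subsection{The Chern--Simons invariant}

Theorem \ref{triality} combines two transpositions. The exchange $b\leftrightarrow c$ comes from the field automorphism $t\mapsto\sqrt{-1}\,t$. It is related to Barrett's isomorphism for $t\mapsto-t$ \cite{Ba} and to March\'e's description of skein algebras at $t=\sqrt{-1}$ \cite{Ma}.

The exchange $a\leftrightarrow c$ is the main point. A class $\kappa\in H^1(M;\BZ/2)$ acts on $\CS_a^b(M)$ by $(-1)^{\la\kappa,a\ra}$, and we must show that its trace on $\CS(M,\beta)$ vanishes when $\la\kappa,b+w\ra=1$. The classical reason is familiar in gauge theory. Tensoring with such a $\kappa$ shifts the Chern--Simons invariant by $1/2$, so $\kappa$ preserves no component of the twisted character variety.

To use this fact we specialize $t$ to a root of unity, where skein modules become sheaves on character varieties \cite{BW}. Roots of unity were used to study the generic dimension in \cite{DKS}, under a tameness hypothesis. Without such a hypothesis, specializations of the whole module do not control the generic dimension. We specialize finite-dimensional pieces instead, and express them through the cohomology of a complex of sheaves on a projective compactification. We then extend the Chern--Simons invariant to the support of this complex, points at infinity included, using the dilogarithm formula of \cite{Ne,GTZ}.

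The second symmetry has a consequence for the KBSM alone.

\begin{pro}\label{even}
If $M$ contains a closed embedded surface of odd Euler characteristic, then $\dim\CS(M)$ is even.
\end{pro}

\section{Proof of Theorems \ref{duality} and \ref{triality} and Proposition \ref{even}}

\subsection{The $PGL_2$ skein module}

The following description appears in \cite{Jo}. We include a proof.

\begin{lemma}\label{pgl}
One has $\CS_{PGL_2}(M)\cong\bigoplus_b\CS_0^b(M)$.
\end{lemma}

\begin{proof}
Build $M$ from a handlebody $H$ of genus $g$ by attaching $2$-handles along curves $\gamma_1,\dots,\gamma_g$, and a $3$-handle. In each skein theory, the module of $M$ is that of $H$ modulo handle slides. By semisimplicity,
$$\CS(H)=\bigoplus_{n_1,\dots,n_g}\Hom(V_0,V_{n_1}^{\otimes2}\otimes\dots\otimes V_{n_g}^{\otimes2}).$$
The same formula holds for skeins ending in a disk of $\partial H$, with $V_0$ replaced by the boundary object. The $PGL_2$ theory retains the summands with all $n_j$ even, which form the part of degree $0\in H_1(H;\BZ/2)$. Hence $\CS_{PGL_2}(M)$ is the degree $0$ part $\tilde\CS_0$ of the quotient $\tilde\CS$ of $\CS(H)$ by slides of two parallel strands.

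A slide of one strand over the $j$th handle is a finger move along an arc from the link to the cocore. The ends of two such arcs can be moved along and around the cocore until they are parallel. So any two slides over this handle, performed together, do not change a class in $\tilde\CS$. Since slides are reversible, the result $s_j(L)\in\tilde\CS$ of a single slide is independent of the arc. Sliding a trivial circle shows that $s_j(L)=-(t^2+t^{-2})^{-1}L\sqcup\gamma_j$.

Thus the $s_j$ are commuting linear involutions, and define an action of $(\BZ/2)^g$ on $\tilde\CS$. The eigenspace of a character $\ve$ is $\CS(M,\beta_\ve)$, where $\beta_\ve$ consists of the cocores with $\ve(s_j)=-1$, closed up in the $3$-handle.

The operator $s_j$ shifts the degree by $[\gamma_j]$, and the subgroup that preserves the degree is $H_2(M;\BZ/2)$. So the part of $\tilde\CS$ whose degree vanishes in $H_1(M;\BZ/2)$ is induced from the representation $\tilde\CS_0$ of this subgroup. By Frobenius reciprocity, $\CS_0^b(M)$ is the eigenspace of $\tilde\CS_0$ for the character $S\mapsto(-1)^{S\cdot b}$. Summing over $b$ gives the lemma.
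\end{proof}

\subsection{From $t$ to $\sqrt{-1}\,t$}

\begin{lemma}\label{galois}
One has $\dim\CS_a^b(M)=\dim\CS_a^{a+b+w}(M)$.
\end{lemma}

\begin{proof}
We use the Whitney congruence in the following form \cite{Li,Ya}. For a closed surface $S$ embedded in an oriented $4$-manifold, with normal Euler number $e(S)$, the residue of $e(S)+2\chi(S)$ modulo $4$ depends only on the mod $2$ homology class of $S$.

Fix a link $\omega$ representing $w$. Let $L\subset M\setminus\omega$ be a framed link that is null-homologous modulo $2$ in $M$. Choose a compact surface $F\subset M\times[0,\infty)$ with boundary $L$, and put
$$f(L)=i^{\,e(F)}(-1)^{\chi(F)+F\cdot(\omega\times[0,\infty))},$$
where $e(F)$ is taken relative to the framing. Two choices $F,F'$ glue, after reflecting $F'$, to a closed surface in $M\times\BR$. This surface is homologous to a surface $S\subset M$, and $e(S)=0$. Hence
$$e(F)-e(F')+2\chi(F)+2\chi(F')\equiv2\chi(S)\equiv2\,S\cdot\omega\pmod4,$$
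which shows that $f(L)$ is well defined.

Adding a disk shows that $f(L\sqcup\bigcirc)=-f(L)$. Adding a flat band shows that $f(L_\infty)=-f(L_0)$. Adding a half-twisted band shows that $f(L_+)=\iota f(L_0)$ for a universal fourth root of unity $\iota$. Let $L_-$ have the opposite crossing. Reflecting the last band gives $f(L_-)=\iota^{-1}f(L_0)$, and rotating it gives $f(L_-)=\iota f(L_\infty)$. Therefore $\iota^2=-1$, and $f$ changes sign under every crossing change. It also changes sign when a strand passes through $\omega$.

Now fix a framed link $\alpha$ in the class $a$, with $\alpha,\beta,\omega$ disjoint. On links of class $a$ disjoint from all three, consider $L\mapsto f(L\cup\alpha)L$, extended semilinearly with respect to the automorphism $t\mapsto\iota t$ of $\BK$. By the rules just found, this map sends each Kauffman relation to a nonzero multiple of itself. It introduces a sign whenever $L$ passes through $\alpha$ or $\omega$. So it induces a semilinear bijection between the parts of degree $a$ of $\CS(M,\beta)$ and $\CS(M,\beta\cup\alpha\cup\omega)$.
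\end{proof}

\subsection{The Heegaard surface}\label{surface}

Fix a simplicial triangulation of $M$ and order its vertices. Within one tetrahedron $\Delta$ we call the vertices $0,1,2,3$, in order. Let $\ve_\Delta=\pm1$ be the coefficient of $\Delta$ in the fundamental cycle.

Let $H$ be a regular neighborhood of the $1$-skeleton, $H'$ the complementary handlebody, and $\Sigma=\partial H$. The faces cut $\Sigma$ into four-holed spheres, one in each tetrahedron $\Delta$, and each contains a copy of the $1$-skeleton of $\Delta$. The edges $(\Delta,ij)$, $i<j$, of these copies are called {\em long}. For every face $\Delta\cap\Delta'$ and each of its vertices, join the two copies of that vertex by a {\em short} edge in $\Sigma$. The resulting graph cuts $\Sigma$ into squares. Let $\fS$ be its regular neighborhood, that is, $\Sigma$ with a disk removed from each square.

Near each vertex of the triangulation the short edges form a connected graph. Contract a spanning tree of it. Then $\fS$ is the thickening of a graph with the same vertices as the triangulation. Its set of edges $\CE$ consists of all long edges and some short loops.

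Represent the class $b$ by a multicurve $\beta\subset\fS$. For a face $ijk$, let $b_{ijk}\in\{0,1\}$ be the mod $2$ intersection number of $\beta$ with the circle in which that face meets $\Sigma$. This is a $2$-cocycle modulo $2$, Poincar\'e dual to $b$.

Let $X=SL_2(\BC)^\CE$, with coordinate ring $\CO$. Define two subvarieties by
\begin{equation}\label{X12}
X_1:\ g_{\Delta,ij}=g_{\Delta',ij},\qquad X_2:\ g_{\Delta,ij}\,g_{\Delta,jk}=(-1)^{b_{ijk}}g_{\Delta,ik}.
\end{equation}
The first equations compare paths that are homotopic in $H$. The second compare paths that are homotopic in $H'$.

A {\em decoration} $v$ consists of a vector $v_i\in\BC^2$ for each vertex and a linear form $v_e$ on $2\times2$ matrices for each short loop. Decorations form a vector space $\CV$. Put $p_e(g,v)=\det(v_i,g_ev_j)$ for $e=(\Delta,ij)$, and $p_e(g,v)=v_e(g_e)$ for a short loop. On $X_1$ these functions annihilate the binomials
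\begin{equation}\label{binom}
p_{\Delta,ij}-p_{\Delta',ij}.
\end{equation}
On $X_2$, for each $\Delta$, they annihilate the Ptolemy trinomial
\begin{equation}\label{trinom}
(-1)^{b_{012}}p_{03}p_{12}+(-1)^{b_{023}}p_{01}p_{23}-(-1)^{b_{013}}p_{02}p_{13},\qquad p_{ij}=p_{\Delta,ij}.
\end{equation}
This is the Pl\"ucker relation for the vectors $v_0,g_{01}v_1,g_{02}v_2,g_{03}v_3$. Let $\CF$ be the set of all polynomials \eqref{binom} and \eqref{trinom}.

For $f\in\CF$, let $P_f$ be the set of points of $\BR_{\ge0}^\CE$ that are coordinatewise at most some point of the Newton polytope of $f$. Let
$$P=[0,1]^\CE+\sum_{f\in\CF}P_f.$$
This is a lattice polytope, and $0\le m'\le m\in P$ implies $m'\in P$. Let $F_n\CO$ be spanned by the monomials in the entries of the $g_e$ whose multidegree lies in $nP$. Put
$$\CZ=\bigoplus_{n\ge0}F_n\CO\,u^n,\qquad\bar X=\operatorname{Proj}\CZ,\qquad Z=\bar X_1\cap\bar X_2.$$
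The projective variety $\bar X$ contains $X$ as the dense open set $u\ne0$, and $\bar X_i$ is the closure of $X_i$. Note that $Z$ can be larger than the closure of $X_1\cap X_2$.

Represent $\kappa\in H^1(M;\BZ/2)$ by a simplicial cocycle. Set $\kappa(e)=\kappa_{ij}$ for $e=(\Delta,ij)$, and $\kappa(e)=0$ for short loops. Then $g_e\mapsto(-1)^{\kappa(e)}g_e$ defines an involution of $\bar X$ that preserves $Z$. The same signs define an involution of the torus $T=(\BC^*)^\CE$ with coordinates $p_e$. We denote both by $\kappa$.

\subsection{The Chern--Simons invariant at infinity}

Define a function $E(\xi,\xi')$ on each of four curves in $\BC^2$:
$$
\begin{array}{lll}
e^\xi+e^{\xi'}=1:&\quad&E=\exp\big(-\Li_2(e^\xi)/2\pi i+n\xi\big),\quad\xi'=\Log(1-e^\xi)+2\pi in,\\[2pt]
e^{\xi'}=1:&&E=\exp(\xi\xi'/2\pi i),\\[2pt]
e^{\xi}=1:&&E=\exp\big(-(\pi^2/6)/2\pi i\big),\\[2pt]
e^\xi+e^{\xi'}=0:&&E=\exp\big((\pi^2/6+\xi'^2/2)/2\pi i\big).
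\end{array}
$$
In the first line the branches are principal. Across the cut $e^\xi>1$ the jump of $\Li_2$ cancels the jump of $n$, so $E$ is holomorphic. On all four curves,
\begin{equation}\label{Erules}
d\log E=\frac{\xi'\,d\xi}{2\pi i},\qquad E(\xi+2\pi im,\xi'+2\pi im')=e^{m'\xi}E(\xi,\xi')\quad(m,m'\in\BZ).
\end{equation}
The last three formulas are the asymptotic forms of the first as $e^\xi\to0,1,\infty$. For the last one, use $\Li_2(z)+\Li_2(1/z)=-\pi^2/6-\frac12\Log^2(-z)$.

For a $1$-cochain $x$ and a $2$-cochain $y$ of the triangulation, define in each tetrahedron
\begin{align*}
A(x)&=x_{03}+x_{12}-x_{02}-x_{13},&\mu(y)&=y_{012}+y_{013},\\
A'(x)&=x_{01}+x_{23}-x_{02}-x_{13},&\mu'(y)&=y_{012}+y_{123}.
\end{align*}
The bilinear form $\sum_\Delta\ve_\Delta A'(x)A(\tilde x)$ is symmetric. Indeed, expanding gives $A\wedge A'=-\delta\psi$, where $\psi_{ijk}=x_{ij}\wedge x_{ik}+x_{ik}\wedge x_{jk}+x_{jk}\wedge x_{ij}$, and a coboundary vanishes on the fundamental cycle.

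Choose, for each tetrahedron, either the trinomial \eqref{trinom} or the sum of two of its terms. Let $Y\subset T$ be the common zero set of these polynomials and of all the binomials \eqref{binom}. For $p\in Y$ choose logarithms $x_{ij}$ of the numbers $p_{\Delta,ij}$, independently of $\Delta$. Then
$$\xi=A(x)+\pi i\mu(b),\qquad\xi'=A'(x)+\pi i\mu'(b)$$
lies on one of the four curves, namely the one given by the choice made for that tetrahedron. Put
$$Q(x)=\sum_\Delta\ve_\Delta\big(\tfrac12A'(x)+\pi i\mu'(b)\big)A(x),\qquad\Psi_Y(p)=e^{-Q(x)/2\pi i}\prod_\Delta E(\xi,\xi')^{\ve_\Delta}.$$

\begin{lemma}\label{sign}
The number $\Psi_Y(p)$ does not depend on the logarithms. The function $\Psi_Y:Y\to\BC^*$ is locally constant, and $\Psi_Y(\kappa p)=(-1)^{\la\kappa,b+w\ra}\Psi_Y(p)$.
\end{lemma}

\begin{proof}
By the symmetry just noted, $dQ=\sum\ve_\Delta\xi'\,d\xi$. So \eqref{Erules} shows that $\Psi_Y$ is locally constant as a function of $x$.

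Replace $x$ by $x+\pi ik$, where $k$ is any integral cochain reducing to $\kappa$. Write $\delta k=2\eta$, so that $\eta$ represents $\kappa^2$ modulo $2$. Then $(\xi,\xi')$ changes by $2\pi i(m,m')$, where
$$m=\tfrac12A(k)=\eta_{012}-\eta_{013},\qquad m'=\tfrac12A'(k)=\eta_{012}+\eta_{123}-k_{12}.$$
The product of the $E$'s is multiplied by $\exp\sum\ve_\Delta m'\big(A(x)+\pi i\mu(b)\big)$. The quantity $Q/2\pi i$ increases by $\sum\ve_\Delta\big(m'A(x)+\pi i\,mm'+\pi i\,m\mu'(b)\big)$. Hence $\Psi_Y$ is multiplied by $(-1)^\nu$, where, modulo $2$ and with $y=\eta+b$,
$$\nu=\sum_\Delta\big(mm'+m\mu'(b)+m'\mu(b)\big)=\sum_\Delta\big(\mu(y)\mu'(y)+\mu(b)\mu'(b)+\kappa_{12}\,\mu(y)\big).$$

For any mod $2$ cocycle $y$, with lift $\tilde y$ taking values in $\{0,1\}$, one has
$$\mu(y)\mu'(y)\equiv y_{012}y_{023}+y_{013}y_{123}\equiv\tfrac12\,\delta\tilde y\pmod2.$$
Since $\sum\ve_\Delta\delta\tilde y=0$, the first two terms of $\nu$ each sum to zero. For the third, put $\phi_{ijk}=\kappa_{jk}y_{ijk}$. The cocycle conditions give $\kappa_{12}\,\mu(y)=y_{012}\kappa_{23}+\delta\phi$. Thus
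$$\nu=\la y\cup\kappa,[M]\ra=\la\kappa,b+w\ra.$$
This is the sign rule. The case $\kappa=0$, with $k$ even, gives independence of the logarithms.
\end{proof}

\begin{lemma}\label{free}
If $\la\kappa,b+w\ra=1$, then $\kappa$ preserves no connected component of $Z$.
\end{lemma}

\begin{proof}
We construct a locally constant function $Z\to\BC^*$ that changes sign under $\kappa$. We first work in a toric variety.

Let $\bar T$ be the projective toric variety of $P$. Its orbits $O_\sigma=T/T_\sigma$ are indexed by the cones of the normal fan. An arc in $T$ whose vector of pole orders lies in the relative interior of $\sigma$ converges to the class in $O_\sigma$ of its vector of leading coefficients. Since the cube is a summand of $P$, the orthant $\BR_{\ge0}^\CE$ is a union of cones. Let $T_+\subset\bar T$ be the corresponding open set, and let $Z_T$ be the intersection of the closures in $T_+$ of the hypersurfaces $\{f=0\}\subset T$, $f\in\CF$.

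For $\ell\ge0$, the linear form $\la\cdot,\ell\ra$ has the same maximum on $P_f$ as on the Newton polytope of $f$. As $P_f$ is a summand of $P$, this maximum is linear in $\ell$ on each cone $\sigma$ of the orthant. So the sum $f_\sigma$ of the terms of $f$ that attain it is the same for all $\ell$ in the relative interior of $\sigma$. If $p\in T$ represents a point of $Z_T\cap O_\sigma$, then $f_\sigma(p)=0$ for all $f$. In particular no $f_\sigma$ is a monomial, and their common zero set $Y_\sigma$ is of the kind treated in Lemma \ref{sign}. It is invariant under the connected group $T_\sigma$. Therefore $\Psi_{Y_\sigma}$ descends to a locally constant function on $Z_T\cap O_\sigma$. Together these functions define $\Psi:Z_T\to\BC^*$, and $\Psi\circ\kappa=-\Psi$.

We claim that $\Psi$ is constant on each irreducible component $C$ of $Z_T$. Let $C\cap O_\sigma$ be dense in $C$. It is connected, so $\Psi$ is constant there. A point $y\in C\cap O_\tau$ is the limit of an analytic arc in $C\cap O_\sigma$. Lift this arc to a meromorphic arc $p(s)$ in $Y_\sigma$. After multiplying by $s^{-j\ell}$, with $\ell$ an integral vector interior to $\sigma$ and $j$ large, its vector of pole orders is interior to $\tau$. Its vector of leading coefficients $\bar p\in Y_\tau$ then represents $y$.

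For real $s\to0^+$, each $\log p_e(s)$ equals $\log\bar p_e$ plus a multiple of $\log s$, up to $O(s)$. Substituting into $Q$ and using the asymptotic forms of $E$, we obtain
$$\Psi_{Y_\sigma}(p(s))=\Psi_{Y_\tau}(\bar p)\,e^{h(\log s)}\,(1+o(1)),$$
where $h$ is a polynomial without constant term. The left side is a nonzero constant. This forces $h=0$ and proves the claim. So $\Psi$ is locally constant on $Z_T$.

Now we return to $\bar X$. For $m\in nP$ the monomial $p(g,v)^m$ belongs to $F_n\CO$. These monomials define a morphism $\pi$ from an open subset of $\bar X\times\CV$ to $\bar T$. Let $\Omega=\pi^{-1}(T_+)$, which is Zariski open.

The fiber of $\Omega$ over any $x\in\bar X$ is nonempty. To see this, write $x=\lim g(s)$ for a meromorphic arc in $X$, and let $\ell_e$ be the pole order of the matrix $g_e(s)$. Since $\det g_e=1$, we have $\ell\ge0$. Long edges have distinct endpoints, so for generic $v$ each $p_e(g(s),v)$ has pole order exactly $\ell_e$. If the vertex $m$ of $P$ maximizes $\la m,\ell\ra$, then $h/p^{nm}$ is bounded along the arc for every $h\in F_n\CO$. Thus $\pi$ is defined at $(x,v)$, and its value $\lim p(g(s),v)$ lies in $T_+$.

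Points of $\Omega$ over $X$ are mapped into $\BC^\CE\cap T_+=T$. So \eqref{binom}, \eqref{trinom} and continuity show that $\pi$ maps $\Omega\cap(Z\times\CV)$ into $Z_T$. The projection of $\Omega\cap(Z\times\CV)$ to $Z$ is open and surjective, with connected fibers. Hence $\Psi\circ\pi$ descends to a locally constant function on $Z$. It changes sign under $\kappa$, because $\pi(\kappa x,v)=\kappa\pi(x,v)$.
\end{proof}

\subsection{Stated skein modules}

Let $R=\BC[t^{\pm1/2}]$, with fraction field $\BK'$. A {\em marking} of an oriented $3$-manifold $W$ is an oriented arc in $\partial W$. The stated skein module $\CS^\st(W)$ \cite{Le18,CL,BL} is spanned over $R$ by framed tangles that end on the markings, with a state $\pm$ at each endpoint. Besides the Kauffman relations, one imposes that a Temperley--Lieb diagram next to a marking may be replaced by its action on the states, regarded as the standard basis of a tensor power of $V_1$.

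For each vertex choose an adjacent boundary circle of $\fS$, with distinct circles for distinct vertices. This is possible by Hall's theorem: each square is adjacent to two vertices, and each vertex to at least two squares. Place a marking on the chosen circle next to each vertex. Stacking makes $\CA=\CS^\st(\fS\times[0,1])$ an algebra.

Let $W$ be obtained from $\fS\times[0,1]$ by gluing $H$ to the bottom, and $W'$ by gluing $H'$ to the top. Each arises by attaching $2$-handles and a $3$-handle. So $\CA$ surjects onto $\CS^\st(W)$ and onto $\CS^\st(W')$, with kernels spanned by handle slides. Let $\theta$ be the automorphism $L\mapsto(-1)^{L\cdot\beta}L$ of $\CA$, and define the left and right ideals
$$I=\ker\big(\CA\to\CS^\st(W)\big),\qquad I'=\theta\big(\ker(\CA\to\CS^\st(W'))\big).$$
The cocycle $\kappa$ acts on $\CA$, with a factor $(-1)^{\kappa(e)}$ for each strand along $e$. This action preserves $I$ and $I'$.

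\begin{lemma}\label{present}
One has $\CA/(I+I')\otimes_R\BK'\cong\CS(M,\beta)\otimes_\BK\BK'$, and $\kappa$ acts by $(-1)^{\la\kappa,a\ra}$ in degree $a$.
\end{lemma}

\begin{proof}
This is a twisted form of the Heegaard splitting formula of \cite{GJS}. The manifold $M^\circ=W\cup W'$ is $M$ with some balls removed, and each boundary sphere has at most one marking. Put $\beta$ in $\fS\times\{1\}$. A slide over an upper handle crosses $\beta$, and the resulting sign is the one inserted by $\theta$. So $\CA/(I+I')$ is the stated skein module of $M^\circ$ twisted by $\beta$.

Over $\BK'$, semisimplicity splits this module according to the color $V_n$ of a single strand entering each marking. A small circle around that strand acts by $-t^{2n+2}-t^{-2n-2}$. The circle can also be pulled off around the boundary sphere, so it acts by $-t^2-t^{-2}$. Hence only the summand with all $n=0$ survives. This summand is $\CS(M,\beta)\otimes\BK'$.
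\end{proof}

Let $\Lambda$ be the monoid of families of integers $\lambda=(m_e,k_e,l_e)_{e\in\CE}$ with $0\le k_e,l_e\le m_e$, and write $m(\lambda)=(m_e)$. In diagrams, the endpoints at a marking are spread along a boundary interval. Let $d_\lambda$ be the diagram with $m_e$ parallel copies of each edge $e$, with $k_e$ states $+$ at one end and $l_e$ at the other. The heights increase along each interval, and so do the states within each bundle of parallel strands. The $d_\lambda$ form an $R$-basis of $\CA$. Indeed, the bands around the edges induce a linear isomorphism $\CO_{t^2}(SL_2)^{\otimes\CE}\cong\CA$, and we have taken the standard basis of each factor \cite{CL,LS}.

Number the half-edges at each vertex $1,2,\dots$ along its interval, in a direction fixed in the next proof. Let $\wt(\lambda)$ be the sum, over all endpoints with state $+$, of the number of the half-edge. This function is additive on $\Lambda$.

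\begin{lemma}\label{leading}
The product $d_\lambda d_{\lambda'}$ is a power of $t^{1/2}$ times $d_{\lambda+\lambda'}$, plus a combination of elements $d_{\lambda''}$ with $m(\lambda'')\le m(\lambda+\lambda')$ and $\wt(\lambda'')<\wt(\lambda+\lambda')$.
\end{lemma}

\begin{proof}
The product is a diagram of parallel strands whose heights are not in the standard order. By the height exchange relations \cite{Le18}, exchanging two consecutive heights multiplies a diagram by $t^{\pm1}$ and, for one of the two orders of opposite states, adds a multiple of the diagram with those states interchanged. In the extra term the state $+$ always moves in the same direction along the interval. Number the half-edges so that this is the decreasing direction. Sorting the heights by half-edge then produces only extra terms of smaller weight.

It remains to multiply within each band. Resolving crossings and reordering states there gives a power of $t^{1/2}$ times the standard diagram, plus diagrams with returning arcs. Removing a returning arc lowers $(m_e,k_e,l_e)$ by $(2,1,1)$.
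\end{proof}

Let $F_n\CA$ be spanned by the $d_\lambda$ with $m(\lambda)\in nP$. By Lemma \ref{leading} this is an algebra filtration. Form the Rees algebra and its left and right modules
$$\CR=\bigoplus_nF_n\CA\,u^n,\qquad\CM=\bigoplus_n\frac{F_n\CA}{F_n\CA\cap I}\,u^n,\qquad\CM'=\bigoplus_n\frac{F_n\CA}{F_n\CA\cap I'}\,u^n.$$
From now on, {\em degree} means the exponent of $u$, and $\gr$ refers to the filtration by weight.

By Gordan's lemma, the monoid $\{(\lambda,n)\mid m(\lambda)\in nP\}$ has finitely many generators $(\lambda_i,n_i)$, $1\le i\le r$, with $n_i>0$. By Lemma \ref{leading}, $\gr\CR$ is a quotient of a skew polynomial ring $B$ in variables $y_1,\dots,y_r$ of degrees $n_i$, which commute up to powers of $t^{1/2}$. Thus $B$ and $\CR$ are Noetherian, and remain so after any commutative Noetherian base change. Finitely generated modules over such algebras are generically flat \cite{ASZ}.

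We may therefore invert a nonzero element of $R$ so that $\CM/u\CM$, $\CM'/u\CM'$ and $\gr\CM$ become flat, and we keep the name $R$. Then the graded pieces of $\CM$ and $\CM'$ are free, and $u$ remains injective on these modules after every specialization of $R$.

\subsection{Roots of unity}

Let $\zeta$ be a root of unity of odd order $N$ at which the inverted element does not vanish. A subscript $\zeta$ denotes the specialization $t^{1/2}=\zeta$. For the original stated skein modules, a subscript $1$ denotes $t^{1/2}=1$. We need two known results.

\smallskip
(a) {\em The classical limit} \cite{CL,KQ,KM,Wa}. For a marked $3$-manifold, $\CS^\st_1$ is a commutative algebra. A spin structure, relative to the markings, determines signs with which the four statings of each arc form a matrix in $SL_2(\CS^\st_1)$, so that these matrices are a representation of the fundamental groupoid based at the markings. This construction is natural for embeddings. For $\fS\times[0,1]$ it gives an isomorphism $\CO\cong\CA_1$.

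\smallskip
(b) {\em The Frobenius map} \cite{BL,KQ}. There is a linear map $\Phi:\CS^\st_1\to\CS^\st_\zeta$, natural for embeddings of marked $3$-manifolds, which replaces each stated arc by $N$ parallel copies. For a thickened surface it is an algebra homomorphism with central image.

\smallskip
We use spin structures restricted from $M^\circ$. At $t^{1/2}=1$, each $d_\lambda$ is, up to sign, a monomial of multidegree $m(\lambda)$ in the matrix entries. So the filtrations on $\CA_1$ and $\CO$ agree. By Lemma \ref{leading}, $\Phi(d_\lambda)$ is a nonzero multiple of $d_{N\lambda}$, plus terms of smaller weight and of multidegree at most $Nm(\lambda)$. Hence
$$\CZ\longrightarrow\CR_\zeta,\qquad hu^n\mapsto\Phi(h)u^{Nn},$$
is a homomorphism into the center. It commutes with $\theta$ and $\kappa$, because $N$ is odd. The elements $z_i=d_{\lambda_i}u^{n_i}$ generate $\CZ$, and the leading term of the image of $z_i$ is a nonzero multiple of $y_i^N$.

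\begin{lemma}\label{support}
The homogeneous ideal of $\bar X_1$ annihilates $\CM_\zeta$, and that of $\bar X_2$ annihilates $\CM'_\zeta$.
\end{lemma}

\begin{proof}
The equations \eqref{X12} express some of the matrices in terms of the others, which are free, so they generate the ideals of $X_1$ and $X_2$. Let $h\in F_n\CO$ vanish on $X_1$. By (a), $h$ maps to zero in $\CS_1^\st(W)$. By (b), $\Phi(h)$ maps to zero in $\CS^\st_\zeta(W)=(\CA/I)_\zeta$. Being central, it annihilates this module. Since $u$ is injective on $\CM_\zeta$, each graded piece of $\CM_\zeta$ embeds in $(\CA/I)_\zeta$. Thus $hu^n$ annihilates $\CM_\zeta$. The same argument applies to $\CM'_\zeta$, where $\theta$ supplies the signs $(-1)^{b_{ijk}}$.
\end{proof}

\begin{lemma}\label{vanishing}
There is an integer $n_0$, independent of $\zeta$, such that the augmented \v Cech complex
$$0\to\CM_\zeta\to\bigoplus_i\CM_\zeta[z_i^{-1}]\to\dots\to\CM_\zeta[(z_1\cdots z_r)^{-1}]\to0$$
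is exact in every degree $n\ge n_0$.
\end{lemma}

\begin{proof}
Resolve $\gr\CM$ by finitely generated graded free $B$-modules. Let $n_0$ bound the degrees of the generators of the first $r+1$ terms. By flatness, the resolution specializes to a resolution of $(\gr\CM)_\zeta=\gr(\CM_\zeta)$.

For $j\ge1$, the elements $y_1^{Nj},\dots,y_r^{Nj}$ form a central regular sequence in $B_\zeta$. Their Koszul cochain complex on $B_\zeta$ has cohomology only at the last term, and only in degrees at most
$$\sum_i(Nj-1)n_i-\sum_iNjn_i<0.$$
It follows from the resolution that their Koszul complex on $\gr(\CM_\zeta)$ is exact in degrees $n\ge n_0$.

This is the associated graded complex of the Koszul complex of $z_1^j,\dots,z_r^j$ on $\CM_\zeta$. The latter is finite-dimensional in each degree, so it too is exact for $n\ge n_0$. Its direct limit over $j$ is the \v Cech complex.
\end{proof}

Let $\CS_{\le n}$ be the image of $F_n\CA\otimes\BK'$ in $\CS(M,\beta)\otimes\BK'$. These spaces are finite-dimensional and stable under $H^1(M;\BZ/2)$, and their union is the whole module.

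\begin{lemma}\label{trace}
If $\la\kappa,b+w\ra=1$, then $\kappa$ has trace zero on $\CS_{\le n}$ for all large $n$.
\end{lemma}

\begin{proof}
Choose a resolution $\CQ_\bullet$ of $\CM'$ by finitely generated free right $\CR$-modules, homogeneous both for the degree and for the parity defined by $\kappa$. Let $K_\bullet=\CQ_\bullet\otimes_\CR\CM$. Each $K_j$ is a finite sum of shifts of $\CM$. The part $K(n)$ of degree $n$ is a complex of free $R$-modules of finite rank, and
$$H_0(K(n))=F_n\CA/(F_n\CA\cap I+F_n\CA\cap I').$$
The direct limit of these modules under multiplication by $u$ is $\CA/(I+I')$.

Take $n$ so large that $n-d\ge n_0$ for the degree $d$ of every generator of $\CQ_0,\dots,\CQ_{r+2}$. Next take $n'\ge n$ so large that the image over $\BK'$ of
\begin{equation}\label{map}
u^{n'-n}:H_0(K(n))\longrightarrow H_0(K(n'))
\end{equation}
maps isomorphically to $\CS_{\le n}$, as Lemma \ref{present} allows. The ranks of \eqref{map} on the two eigenspaces of $\kappa$ are determined by the ranks of finitely many matrices over $R$. Finally, take $\zeta$ as above, such that none of these ranks changes under specialization. It suffices to show that $\kappa$ has trace zero on the image of \eqref{map} at $\zeta$.

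The complex $K_\zeta$ of $\CZ$-modules defines a complex $\CK(n)$ of quasi-coherent sheaves on $\bar X$. Its sections over the affine set $z_i\ne0$ are the elements of degree $n$ of $K_\zeta[z_i^{-1}]$. Compute its hypercohomology with this cover by $r$ open sets. Lemma \ref{vanishing} applies to $K_0,\dots,K_{r+2}$, and later terms do not affect $\BH^0$. Hence
$$H_0(K(n)_\zeta)\cong\BH^0(\bar X,\CK(n)).$$
The same holds for $n'$, and \eqref{map} is induced by a morphism $\CK(n)\to\CK(n')$.

Since $\CM'$ is flat over $R$, the homology of $K_\zeta$ is $\Tor^{\CR_\zeta}_\bullet(\CM'_\zeta,\CM_\zeta)$. It is annihilated by both ideals in Lemma \ref{support}. So $\CK(n)$ and $\CK(n')$ are exact outside $Z$. For each connected component $C$ of $Z$, let $U_C\subset\bar X$ be the complement of the other components. The complexes are exact on $U_C\cap U_{C'}$ for $C\ne C'$. By Mayer--Vietoris,
$$\BH^0(\bar X,\CK(n))=\bigoplus_C\BH^0(U_C,\CK(n)),$$
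and likewise for $n'$. The image of \eqref{map} at $\zeta$ is therefore a direct sum indexed by the components of $Z$. By Lemma \ref{free}, $\kappa$ permutes the summands without fixing any of them. Its trace is zero.
\end{proof}

\subsection{Proof of Theorems \ref{duality} and \ref{triality}}

The group $H^1(M;\BZ/2)$ is finite, so for large $n$ Lemma \ref{trace} applies to all $\kappa$ at once. Let $D_n(a)$ be the dimension of the part of $\CS_{\le n}$ in the homology class $a$. Then
$$\sum_a(-1)^{\la\kappa,a\ra}D_n(a)=0\qquad\text{whenever }\la\kappa,b+w\ra=1.$$
By Fourier inversion, $D_n(a)=D_n(a+b+w)$. Letting $n\to\infty$, we obtain
\begin{equation}\label{T}
\dim\CS_a^b(M)=\dim\CS^b_{a+b+w}(M).
\end{equation}
This is the transposition $a\leftrightarrow c$, and Lemma \ref{galois} is the transposition $b\leftrightarrow c$. They generate all permutations of $a,b,c$, which proves Theorem \ref{triality}.

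By Theorem \ref{triality} and Lemma \ref{pgl},
$$\dim\CS(M)=\sum_a\dim\CS_a^0(M)=\sum_a\dim\CS_0^a(M)=\dim\CS_{PGL_2}(M).$$
This proves Theorem \ref{duality}.

\subsection{Proof of Proposition \ref{even}}

The hypothesis says that $w\ne0$. By \eqref{T} with $b=0$, the summands $\CS_a^0(M)$ and $\CS^0_{a+w}(M)$ have the same dimension, which is finite by \cite{GJS}. So the summands of $\CS(M)$ fall into pairs of equal dimension, and the proposition follows.

We close with the form of the duality in which the two sides have different parameters, as in \cite{Jo}.

\begin{corollary}
Let $t_1,t_2\in\BC$ be transcendental. For every closed oriented $3$-manifold, the $SL_2$ skein module at $t_1$ and the $PGL_2$ skein module at $t_2$ are isomorphic complex vector spaces.
\end{corollary}

\begin{proof}
Both skein modules are defined over $\mathbb Q(t)$. Specializing $t$ to a transcendental number is a field extension, so it preserves dimensions. Now apply Theorem \ref{duality}.
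\end{proof}

\begin{remark}
Lemma \ref{galois} comes from an explicit map, but \eqref{T} is only an equality of dimensions. Thus the proof does not provide a preferred isomorphism in Theorem \ref{duality}. We make no claim here about groups of higher rank.
\end{remark}

\end{document}
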